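\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{construction}{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
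\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sR}{\mathsf{R}}

\begin{document}
\title[THE CHOW RINGS OF $\mathcal{M}_{3,n}$ AND $\mathcal{M}_{4,n}$]{THE CHOW RINGS OF THE STACKS OF POINTED SMOOTH CURVES OF GENUS THREE AND FOUR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational Chow ring of $\cM_{3,n}$ is tautological if and only if $n\leq14$, and that the one of $\cM_{4,n}$ is tautological if and only if $n\leq15$. We deduce this from a statement in every genus: the Chow ring of the stack of $n$-pointed smooth triple covers of the line of genus $g$ is generated by divisors for $n\leq2g+7$. The proof relates covers of different genera through two correspondences which satisfy the commutation relation of $\mathfrak{sl}_2$. As a corollary, we bound the Galois representations which occur in the cohomology of $\Mbar_{3,n}$ for $n\leq14$, as predicted by the Langlands program.
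\end{abstract}

\maketitle

\section{Introduction}
We work over an algebraically closed field $k$ of characteristic zero, which in this introduction is $\mathbb{C}$. Chow groups have rational coefficients. The tautological ring of $\cM_{g,n}$ is the subring of $\CH^*(\cM_{g,n})$ generated by the $\kappa$ and $\psi$ classes.

The study of these rings begins with Mumford~\cite{Mum83}, and a basic problem is to find the pairs $(g,n)$ for which every class is tautological; see the survey~\cite{Lar26}. Without markings, this holds for $g=3,4$ by Faber~\cite{Fab90}, and it has been extended up to $g=9$, see~\cite{CL24} and the references there. In genus one it holds for $n\leq10$ by Belorousski~\cite{Bel98}, and fails afterwards.

In genus three and four, Canning and Larson~\cite{CLa} proved that the Chow ring is tautological for $n\leq11$. They present each stratum of $\cM_{g,n}$ by a vector bundle over a space of point configurations. This needs the points to impose independent conditions on the equation of the curve, which may fail for $12$ points of a plane quartic. For trigonal curves of genus $g$ their method reaches $n\leq g+7$, see~\cite[Section 9]{CLa}. In genus five, Liu~\cite{Liu25} has gone further by analyzing the dependent configurations. In genus three and four, $n\leq11$ is to our knowledge the best known range.

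In the other direction, $\Mbar_{3,15}$ has a non-zero holomorphic form~\cite{CFG20}, and van Zelm~\cite{vZ18} found a non-tautological class for $(g,n)=(4,16)$. This leaves seven cases, and we settle all of them.

Recall that a stack $X$ has the \emph{Chow--K\"unneth generation property} (CKgP) if $\CH_*(X)\otimes\CH_*(T)\to\CH_*(X\times T)$ is surjective for every stack $T$ of finite type which is stratified by quotient stacks.

\begin{theorem}\label{thm:main}
Let $n\geq0$.
\begin{itemize}
\item The ring $\CH^*(\cM_{3,n})$ is tautological if and only if $n\leq14$.
\item The ring $\CH^*(\cM_{4,n})$ is tautological if and only if $n\leq15$.
\end{itemize}
In these ranges the stack has the CKgP. Outside them, its Chow ring has infinite dimension over $\mathbb{Q}$.
\end{theorem}

Let $\cH_{d,g,n}$ be the stack of degree $d$ covers $f:C\to R$, where $C$ is a smooth connected curve of genus $g$ with distinct points $p_1,\ldots,p_n$, and $R$ is a smooth curve of genus zero. Put $\cH_{d,g}=\cH_{d,g,0}$. Let $\psi_i$ and $\eta_i$ be the first Chern classes of the cotangent lines of $C$ at $p_i$ and of $R$ at $f(p_i)$. The main step is the following.

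\begin{theorem}\label{thm:trigonal}
Let $g\geq2$ and $n\leq2g+7$. Then $\CH^*(\cH_{3,g,n})$ is generated by $\kappa_1$, the $\psi_i$ and the $\eta_i$, and $\cH_{3,g,n}$ has the CKgP.
\end{theorem}

The bound is optimal for $g=3,4$, see Remark~\ref{rmk:optimal}. We make no claim about its optimality in other genera.

Theorem~\ref{thm:main} has consequences in cohomology. Let $S[w]$ be the Galois representation attached to the elliptic cusp forms of level one and weight $w$, and let $S[6,8]$ be the one attached to the genus two Siegel cusp form of weight $\Sym^6\otimes\det^8$.

\begin{corollary}\label{cor:cohomology}
In the ranges of Theorem~\ref{thm:main}, the pure cohomology $\bigoplus_jW_j\mathrm{H}^j(\cM_{g,n})$ is tautological. Moreover, for $n\leq14$, every irreducible constituent of $\mathrm{H}^*(\Mbar_{3,n,\overline{\mathbb{Q}}},\mathbb{Q}_\ell)$ is a Tate twist of one of $\mathbb{Q}_\ell$, $S[12]$, $S[16]$, $S[18]$, $S[6,8]$.
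\end{corollary}

Bergstr\"om and Faber~\cite{BF23} deduce a list of possible constituents from a conjectural form of the Langlands correspondence, and base on it their computation of the cohomology of $\Mbar_{3,n}$ for $n\leq14$. For these stacks, the corollary confirms their list unconditionally.

\subsection*{The general idea.}
We mark points in finitely many distinct fibers of the cover, and we allow the cover to be any integral curve. In each arithmetic genus $g$ this gives a smooth stack $\cX_g$. For $g$ large the points impose independent conditions, so we know generators for the Chow ring of $\cX_g$. The problem is to come back down to a given genus.

Gluing two points of a fiber defines a correspondence $L$ from $\cX_g$ to $\cX_{g+1}$. Let $\Lambda$ be its transpose. For triple covers with $N$ marked points we prove that, on the relevant part of the Chow ring,
\[
\Lambda L-L\Lambda=6g+24-\Omega .
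\]
Here $\Omega$ permutes the points of the marked fibers, and its eigenvalues on the locus of smooth curves are at most $3N$. The image of $L$ is supported on singular curves. Hence, if $N<2g+8$, every operator $\Lambda^rL^r$ becomes invertible on the locus of smooth curves, and every class there comes from an arbitrarily large genus. No dependent configuration has to be classified.

We also need the hyperelliptic loci of $\cM_{3,n}$ and $\cM_{4,n}$ slightly beyond the range $n\leq2g+6$ of~\cite{CLb}. For this reason we carry double covers along in the argument.

Several ingredients come from earlier work. For cyclic covers, Landi~\cite[Section 2]{Lan23} separates the locus where the marked points have distinct images and presents it by one equation for each fiber; our $\cX_g$ extends that presentation. Lemma~\ref{lem:large} adapts the vector bundle argument of~\cite{CLa}. The relation between roots of a binary cubic form and subrings of a cubic ring is used in~\cite{BST13}, and in geometric form in~\cite{Zha13,Kur25}. The way we compute the commutator follows Nakajima~\cite{Nak97}; see also~\cite{Ren18}.

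\subsection*{The structure of the paper.}
Section~\ref{sec:stacks} introduces the stacks $\cX_g$, and Section~\ref{sec:corr} the correspondences. The commutator is computed in Section~\ref{sec:commutator}. In Section~\ref{sec:hurwitz} we prove Theorem~\ref{thm:trigonal}, and in Section~\ref{sec:final} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:cohomology}.

\section{Description of $\cT_g$ and $\cX_g$}\label{sec:stacks}
Fix $d\in\{2,3\}$, and write $e=g+d-1$.

\subsection{The stack of integral covers}
A \emph{form} of genus $g$ is a pair $(E,F)$ on $\PP^1$ of the following kind. We often denote it just by $F$.
\begin{itemize}
\item If $d=3$, then $E$ is a bundle of rank $2$ and degree $e$, and $F$ is a section of $\Sym^3E\otimes\det E^{-1}$. We let $C_F$ be the zero scheme of $F$ in $\PP(E)=\mathrm{Proj}\,\Sym E$.
\item If $d=2$, then $E$ is a line bundle of degree $e$, and $F$ is a section of $E^{\otimes2}$. We let $C_F$ be the curve $y^2=F$ in the total space of $E$.
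\end{itemize}
Thus a form is a map $\PP^1\to[W/G]$. Here $G=\mathrm{GL}_2$ and $W=\Sym^3k^2\otimes\det^{-1}$ if $d=3$, while $G=\mathbb{G}_m$ acts on $W=k$ with weight $2$ if $d=2$. We write $W_E$ for the bundle of which $F$ is a section.

Forms are equivalent, in families, to finite flat covers of $\PP^1$ of degree $d$ and arithmetic genus $g$. The cover is $C_F$, except when $d=3$ and $F$ vanishes on a whole fiber, in which case the cover is not Gorenstein. See~\cite{Mir85} and~\cite[Section 3]{BV12}. Let $\cT_g$ be the stack of forms whose cover is integral, and let $\cT_g^{\sm}$ be the open substack where $C_F$ is smooth.

All our constructions make sense with $\PP^1$ replaced by a Brauer--Severi curve. They therefore descend to stacks over $\mathrm{B}\PGL_2$, which we write as quotients. For instance, $\cH_{d,g}=[\cT_g^{\sm}/\PGL_2]$.

\begin{lemma}\label{lem:T}
The stack $\cT_g$ is empty for $g<0$. For $g\geq0$ it is a smooth, irreducible, separated Deligne--Mumford stack of finite type and dimension $2e$. Its general point is a smooth simply branched cover.
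\end{lemma}
\begin{proof}
An integral curve has non-negative arithmetic genus. Let $d=3$, and write $E=\cO(e_1)u\oplus\cO(e_2)v$ with $e_1\leq e_2$. Then
\begin{equation}\label{eq:split}
W_E=\cO(2e_1-e_2)u^3\oplus\cO(e_1)u^2v\oplus\cO(e_2)uv^2\oplus\cO(2e_2-e_1)v^3.
\end{equation}
By integrality the coefficient of $u^3$ in $F$ is not zero, so $2e_1\geq e_2$. Hence finitely many $E$ occur, they are globally generated, and $\mathrm{H}^1(W_E)=0$. The same is clear for $d=2$. Therefore $\cT_g$ is open in a vector bundle over an open substack of the smooth irreducible stack of bundles $E$. Its dimension is $\chi(W_E)-\chi(\mathcal{E}nd\,E)=2e$. Smooth simply branched covers exist for all $g\geq0$, so they are dense.

Our covers are generically \'etale, so their automorphism groups are finite. Consider two families over a discrete valuation ring $D$, and an isomorphism of their generic fibers. It extends over the generic point of the special fiber of $\PP^1_D$, where both covers are \'etale. Being an isomorphism of vector bundles on a regular surface, it then extends over the remaining closed points. This proves separatedness.
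\end{proof}

\subsection{Marked fibers}
Fix $m\geq0$ and $\epsilon_1,\ldots,\epsilon_m\in\{1,\ldots,d-1\}$, and put $N=\sum\epsilon_i$. Let $\Conf$ be the variety of tuples $x=(x_1,\ldots,x_m)$ of distinct points of $\PP^1$.

\begin{definition}
A \emph{marking} of $(F,x)\in\cT_g\times\Conf$ consists, for each $i$, of the following.
\begin{itemize}
\item If $d=3$, points $p_{ij}\in\PP(E_{x_i})$ for $1\leq j\leq\epsilon_i$, such that the cubic $F(x_i)$ vanishes on the divisor $\sum_jp_{ij}$.
\item If $d=2$, a point $p_{i1}\in E_{x_i}$ whose square is $F(x_i)$.
\end{itemize}
We let $\cX_g\to\cT_g\times\Conf$ be the projective morphism parametrizing markings, and $\cX_g^{\sm}$ the preimage of $\cT_g^{\sm}\times\Conf$.
\end{definition}

\begin{lemma}\label{lem:X}
For $g\geq0$, the stack $\cX_g$ is smooth and irreducible of dimension $2e+m$.
\end{lemma}
\begin{proof}
We claim that the evaluation map $\cT_g\times\Conf\to[W/G]^m$ is smooth. The pullback by $F$ of the tangent complex of $[W/G]$ is the map $\mathcal{E}nd\,E\to W_E$ given by acting on $F$, placed in degrees $-1$ and $0$. We have $\dim G=\dim W$, and the elements of $W$ with non-zero discriminant have finite stabilizer. So this map is injective, and its cokernel $Q$ is a torsion sheaf. For fixed $x$, the differential of the evaluation map is
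\[
\mathrm{H}^0(Q)\longrightarrow\textstyle\bigoplus_iQ\otimes k(x_i).
\]
It is surjective because $Q$ is torsion and the $x_i$ are distinct. As source and target are smooth stacks, the claim follows.

Now $\cX_g$ is the pullback of $\prod_i[W_{\epsilon_i}/G]$, where $W_\epsilon\to W$ parametrizes markings of one fiber. For $d=3$ the variety $W_\epsilon$ is a vector bundle of rank $4-\epsilon$ over $(\PP^1)^\epsilon$, and for $d=2$ it is $\mathbb{A}^1$. Hence $\cX_g$ is smooth of the stated dimension, and the locus where no $x_i$ is a branch point is dense. This locus is \'etale over $\cT_g\times\Conf$. It is irreducible because a simply branched cover has monodromy $S_d$.
\end{proof}

\subsection{The case of large genus}
Let $\cB_g$ be the smooth stack obtained by forgetting $F$. It parametrizes a globally generated $E$, a point $x\in\Conf$ and, if $d=3$, arbitrary points $p_{ij}\in\PP(E_{x_i})$.

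If $\epsilon_i=2$, let $\sigma_i$ be the involution of $\cX_g$ and of $\cB_g$ which exchanges $p_{i1}$ and $p_{i2}$. A class is \emph{alternating} if every $\sigma_i$ acts on it by $-1$; this is no condition if all $\epsilon_i$ equal $1$. We let
\[
\sR_g\subset\sV_g\subset\CH^*([\cX_g/\PGL_2])
\]
be, respectively, the space of pullbacks of alternating classes on $[\cB_g/\PGL_2]$ and the space of all alternating classes.

\begin{lemma}\label{lem:large}
If $e\geq3m$, then $\sR_g=\sV_g$.
\end{lemma}
\begin{proof}
For $d=2$ the values $F(x_i)$ can be prescribed arbitrarily. So $\cX_g$ is open in an affine bundle over the vector bundle $\bigoplus_iE_{x_i}$ on $\cB_g$.

Let $d=3$. Take a point of $\cX_g$, and let $Z\subset\PP(E)$ be the subscheme of length $N$ given by the marking. We show that $Z$ imposes independent conditions on $\mathrm{H}^0(W_E)$, using~\eqref{eq:split}. The scheme $Z\cap\{v=0\}$ consists of reduced points lying over distinct zeros of the coefficient of $u^3$ in $F$. There are at most $2e_1-e_2$ of them, so the sections of the first summand take arbitrary values there. The other three summands have degree at least $e_1\geq e/3\geq m$. Their sections restrict to arbitrary cubics divisible by $v$ on the $m$ fibers, so they surject onto $v\cO_Z$. This proves independence. By cohomology and base change, $\cX_g$ is open in a vector bundle over an open substack of $\cB_g$.

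In both cases the description is $\PGL_2$-equivariant, so the pullback is surjective. It remains so on alternating classes.
\end{proof}

\section{Description of the correspondences $L$, $\Lambda$ and $\Omega$}\label{sec:corr}

\subsection{Elementary modifications}
Put $Y_F=C_F$ if $d=3$, and $Y_F=\PP^1$ if $d=2$. These curves form a flat projective family $\cY_g\to\cT_g$ with smooth connected general fiber, so $\cY_g$ is integral. For $P\in Y_F$, let $a(P)$ be its image in $\PP^1$.

\begin{construction}
To $(F,P)\in\cY_g$ we associate a form $(E_P,F_P)\in\cT_{g+1}$. The bundle $E_P$ contains $E$ with colength one at $a(P)$, and $F_P$ coincides with $F$ away from $a(P)$. Let $t$ be a local equation of $a(P)$.

If $d=2$, put $E_P=E(a(P))$. In local trivializations $F_P=t^2F$.

If $d=3$, choose a local basis $u,v$ of $E$ such that $P$ is the point $t=v=0$. Let $E_P$ be generated by $u$ and $w=v/t$. Then
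\begin{equation}\label{eq:elm}
\begin{aligned}
F&=(tf_0u^3+f_1u^2v+f_2uv^2+f_3v^3)/(u\wedge v),\\
F_P&=(f_0u^3+f_1u^2w+tf_2uw^2+t^2f_3w^3)/(u\wedge w).
\end{aligned}
\end{equation}
The bundle $E_P$ is defined for every $P\in\PP(E)$, and every bundle containing $E$ with colength one arises in this way. The form $F$ stays regular on $E_P$ exactly when $P\in C_F$. Let $P^+\in\PP(E_P)$ be the point $t=u=0$; it determines $E\subset E_P$.
\end{construction}

\begin{lemma}\label{lem:elm}
The following holds.
\begin{enumerate}
\item The construction identifies $\cY_g$ with the zero scheme of the first jet of the universal form over $\cT_{g+1}$. The jet is taken on $\PP(E)$ if $d=3$, and on $\PP^1$ if $d=2$. Thus $\cY_g\to\cT_{g+1}$ is projective, and its fiber over $F^+$ is the set of singular points of $C_{F^+}$.
\item If $d=3$, then $F_P$ vanishes on the fiber over $a(P)$ if and only if $C_F$ is singular at $P$.
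\item Suppose that $C_F$ is smooth. Then $C_{F_P}$ is finite over $\PP^1$ and has exactly one singular point. The identification away from $a(P)$ extends, in families, to a morphism $\nu:C_F\to C_{F_P}$. If $a(P)$ is not a branch point, then $\nu$ glues two points of the fiber to a node. For $d=3$ these are the two points other than $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $d=2$ is immediate. Let $d=3$. The formulas~\eqref{eq:elm} hold over any base, and the second line is the general form lying in $(t,u)^2$. This gives (1). Both conditions in (2) say that $f_0$ and $f_1$ vanish at $a(P)$.

In (3), the cubic $F_P(a(P))$ is non-zero by (2), so it has only one multiple root. The birational map $\PP(E)\dashrightarrow\PP(E_P)$ blows up $P$ and contracts the strict transform of the fiber to $P^+$. It is regular on $C_F$, since a section of a smooth family of curves is a Cartier divisor. The last assertions follow from this description.
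\end{proof}

Let $\mathcal{D}$ be the divisor on $\cT_{g+1}$ obtained by pushing forward $[\cY_g]$.

\begin{lemma}\label{lem:degree}
Let $C_F$ be smooth. The pullback of $\mathcal{D}$ along $Y_F\to\cT_{g+1}$ has degree
\[
\delta_g=\begin{cases}6g+24&\text{if }d=3,\\ 8g+12&\text{if }d=2.\end{cases}
\]
\end{lemma}
\begin{proof}
The zero scheme in Lemma~\ref{lem:elm}(1) has the expected dimension. So the class of $\mathcal{D}$ is the pushforward of the top Chern class of the bundle of first jets. On the surface $Y_F\times\PP^1$, let $h$ be the class of $Y_F\times\{\mathrm{pt}\}$ and let $\gamma$ be the graph of $a$. Let $c_1=eh+\gamma$ and $c_2$ be the Chern classes of the family of bundles $E_P$.

If $d=2$, then $h\gamma=1$ and $\gamma^2=2$, and the degree is $2c_1(2c_1-2h)=8e+4=8g+12$.

If $d=3$, then $h\gamma=3$ and $\gamma^2=6$. Let $\zeta=c_1(\cO(1))$ on $\PP(E_P)$. The Chern roots of the jet bundle are $3\zeta-c_1$, $3\zeta-c_1-2h$ and $\zeta$. Since $\zeta^2=c_1\zeta-c_2$, their product has degree
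\[
4c_1^2-9c_2-4c_1h.
\]
We have $c_1^2=6e+6$ and $c_1h=3$. On $C_F$ the bundles $E$ and $\cO_{\PP(E)}(1)$ have degrees $3e$ and $2e$, so $K=\ker(E\to\cO_{\PP(E)}(1))$ has degree $e$. The quotient $E_P/E$ is generated by $v/t$, so it is the restriction of $K(\gamma)$ to $\gamma$. Therefore
\[
1+c_1+c_2=(1+eh)\,\frac{1+c_1(K)+\gamma}{1+c_1(K)},
\]
and $c_2=3e-e=2e$. The degree is $24e+24-18e-12=6e+12=6g+24$.
\end{proof}

\subsection{The three correspondences}
A correspondence between smooth separated Deligne--Mumford stacks $X$ and $X'$ will be a cycle on $X\times X'$ whose support is proper over both factors. Correspondences act on Chow groups, and they compose by refined intersection; see~\cite[Chapter 8 and Remark 16.1]{Ful98} and~\cite{Vis89}. The composite is a class on the set-theoretic composite of the supports. When that set has at most the expected dimension, the composite is a well-defined cycle, which can be computed on open substacks.

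This will always be the case below. Our cycles are $\PGL_2$-invariant, and their multiplicities do not change under smooth pullback. Hence the identities between them also hold on the approximations of~\cite{EG98}, and give identities of operators on the Chow groups of the quotients by $\PGL_2$.

\begin{construction}
Let $\cZ$ be one of the stacks
\[
\cT_g,\qquad\cY_g,\qquad\cY_g\times_{\cT_g}\cY_g.
\]
It is irreducible, and flat over $\cT_g$. A point of $\cZ$ gives two forms $(F',F'')$, namely $(F,F)$, $(F,F_P)$ and $(F_{P'},F_{P''})$ in the three cases. Let $\widetilde{\cZ}\to\cZ\times\Conf$ parametrize a marking of $(F',x)$ together with a marking of $(F'',x)$. The two projections of $\widetilde{\cZ}$ to the stacks of marked forms are proper.

When $a(P)$ differs from all the $x_i$, markings of $F$ and of $F_P$ are the same thing. Let $\Gamma_g\subset\widetilde{\cY}_g$ be the closure of the graph of this identification. It is integral of dimension $\dim\cX_g+1$. We define $L$ as the pushforward of $[\Gamma_g]$ to $\cX_g\times\cX_{g+1}$, and $\Lambda$ as its transpose.

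If $\xi\in\cX_g$ and no $x_i$ is a branch point, the permutations of the fiber of $C_F$ over $x_i$ act on the markings. We define $\Omega$ on $\cX_g\times\cX_g$ as the closure of the correspondence
\[
\xi\longmapsto\sum_{i=1}^m\sum_{\tau}(\xi-\tau\xi),
\]
where $\tau$ runs over the transpositions of the fiber over $x_i$.
\end{construction}

The three correspondences commute with the $\sigma_i$. They give operators
\[
L:\sV_g\to\sV_{g+1},\qquad\Lambda:\sV_{g+1}\to\sV_g,\qquad\Omega:\sV_g\to\sV_g.
\]

\begin{proposition}\label{prop:lowering}
We have $\Lambda(\sR_{g+1})\subset\sR_g$.
\end{proposition}
\begin{proof}
All classes in this proof are $\PGL_2$-equivariant. If $d=2$, then $\Gamma_g=\cX_g\times\PP^1$, and its map to $\cB_{g+1}$ factors through $\cB_g\times\PP^1$. The statement follows by base change.

Let $d=3$. Let $\cQ\to\cB_g$ be the smooth projective morphism which parametrizes a point $P\in\PP(E)$ and points $p_{ij}^+\in\PP((E_P)_{x_i})$. It comes with a map $\cQ\to\cB_{g+1}$. The stack $\Gamma_g$ is closed of codimension $N+1$ in $\cQ'=\cQ\times_{\cB_g}\cX_g$. Consider on $\cQ'$ the equation $F(P)=0$, and the $N$ equations which ask the composite
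\begin{equation}\label{eq:graph}
\ker\bigl(E_{x_i}\to\cO(1)_{p_{ij}}\bigr)\longrightarrow(E_P)_{x_i}\longrightarrow\cO(1)_{p_{ij}^+}
\end{equation}
to vanish. They are sections of line bundles pulled back from $\cQ$. Where $a(P)$ differs from all the $x_i$, their zero scheme is $\Gamma_g$.

If $a(P)=x_i$, then~\eqref{eq:graph} vanishes if and only if $p_{ij}=P$ or $p_{ij}^+=P^+$. Hence the rest of the zero scheme is the union of the loci $D_{i,A}$, for $A\subset\{1,\ldots,\epsilon_i\}$, on which
\[
a(P)=x_i,\qquad p_{ij}=P\ \text{ for }j\in A,\qquad p_{ij}^+=P^+\ \text{ for }j\notin A.
\]
There are three cases.
\begin{itemize}
\item If $A=\emptyset$, then $D_{i,A}$ is the proper closed subset $F(P)=0$ of a $\PP^1$-bundle over $\cX_g$. Its dimension is smaller than $\dim\Gamma_g$.
\item If $|A|=1$, then $D_{i,A}$ is the preimage of a closed substack of $\cQ$ which is a $\PP^1$-bundle over $\cB_g$. It is irreducible of dimension $\dim\Gamma_g$, and its class is pulled back from $\cQ$.
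\item If $|A|=2$, then $D_{i,A}$ is a $(\PP^1\times\PP^1)$-bundle over the divisor $\{p_{i1}=p_{i2}\}$ of $\cX_g$. Its dimension is $\dim\Gamma_g$.
\end{itemize}
So the $N+1$ equations meet properly. It follows that $[\Gamma_g]$ is the sum of a class pulled back from $\cQ$ and of cycles lying over the divisors $\{p_{i1}=p_{i2}\}$.

Let $\beta\in\sR_{g+1}$. By base change for $\cQ\to\cB_g$, we get $\Lambda\beta=\beta_0+\sum_i\beta_i$, where $\beta_0$ is pulled back from $\cB_g$ and $\beta_i$ is supported on $\{p_{i1}=p_{i2}\}$. The involution $\sigma_i$ is the identity on this divisor, so it fixes $\beta_i$. Applying the projector $\prod_{\epsilon_i=2}(1-\sigma_i)/2$ we obtain $\Lambda\beta\in\sR_g$.
\end{proof}

\section{Computation of $\Lambda L-L\Lambda$}\label{sec:commutator}

\subsection{A dimension count}
We call a correspondence \emph{negligible} if each of its components is stable under some $\sigma_i$ acting on the source alone. A negligible correspondence kills all alternating classes.

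\begin{lemma}\label{lem:dimension}
Let $\cZ$ be $\cT_g$, $\cY_g$ or $\cY_g\times_{\cT_g}\cY_g$. Then $\dim\widetilde{\cZ}=\dim\cZ+m$. Every component of this dimension either dominates $\cZ\times\Conf$ or gives a negligible correspondence.
\end{lemma}
\begin{proof}
For $d=2$ the map $\widetilde{\cZ}\to\cZ\times\Conf$ is finite, so let $d=3$. Take a component of $\widetilde{\cZ}$, and let $c$ be the codimension of its image in $\cZ\times\Conf$. At a general point of this image, put
\[
J=\{i:F(x_i)=0\},\quad I'=\{i\notin J:F'(x_i)=0\},\quad I''=\{i\notin J:F''(x_i)=0\}.
\]
Suppose that $i\in I'$. By Lemma~\ref{lem:elm}(2), the form $F'$ is the modification of $F$ at a singular point of $C_F$ over $x_i$. In particular $|I'|\leq1$. The same holds for $I''$.

The reduced fiber of $\widetilde{\cZ}$ is a product of finite sets, of a factor $(\PP^1)^{\epsilon_i}$ for each $i$ with $F'(x_i)=0$, and of another such factor for each $i$ with $F''(x_i)=0$. Its dimension $\phi$ satisfies
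\begin{equation}\label{eq:fiber}
\phi\leq4|J|+2|I'|+2|I''|.
\end{equation}

We now bound $c$. Replacing $E$ by $E(-\sum_{i\in J}x_i)$ identifies the locus in $\cT_g\times\Conf$ where $F(x_i)=0$ for all $i\in J$ with $\cT_{g-2|J|}\times\Conf$. By Lemma~\ref{lem:T}, this gives $c\geq4|J|$. Suppose that $I=I'\cup I''$ is not empty. Then the form in $\cT_{g-2|J|}$ is singular, which is one more condition. Each $x_i$ with $i\in I$ is one of its finitely many branch points. Finally, if $I'$ is not empty then the center of the modification $F'$ is determined, and similarly for $I''$. Hence in this case
\begin{equation}\label{eq:codim}
c\geq4|J|+1+|I|+|I'|+|I''|\geq4|J|+2|I'|+2|I''|.
\end{equation}
In all cases $\phi\leq c$, which proves the first statement.

Suppose that the component has dimension $\dim\cZ+m$ and that $c>0$. Then $\phi=c$ and all the inequalities above are equalities. Equality in~\eqref{eq:codim} forces $I'=I''$. Equality in~\eqref{eq:fiber} then gives an index $i$ with $\epsilon_i=2$ and $F'(x_i)=F''(x_i)=0$. The general fiber of our component is a union of components of the fiber of $\widetilde{\cZ}$. Each of these contains the whole factor $(\PP^1)^2$ on which $\sigma_i$ acts, so the component is stable under $\sigma_i$.
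\end{proof}

\subsection{The commutation relations}
\begin{proposition}\label{prop:omega}
On $\sV_g$ we have $\Omega L=L\Omega$.
\end{proposition}
\begin{proof}
Both composites have dimension $\dim\cY_g+m$ and are supported on the image of $\widetilde{\cY}_g$. Consider the open substack of $\cX_g\times\cX_{g+1}$ where no $x_i$ is a branch point of either form. There $a(P)\neq x_i$, so the marked fibers of $F$ and $F_P$ are identified, and the two composites agree. By Lemma~\ref{lem:dimension} their difference is negligible.
\end{proof}

Let $\cX_g^\circ\subset\cX_g^{\sm}$ be the open substack where no $x_i$ is a branch point.

\begin{lemma}\label{lem:generic}
On $\cX_g^\circ\times\cX_g$ we have the equality of cycles $\Lambda L=\delta_g-\Omega$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:elm}(3), the restriction of $\Gamma_g$ to $\cX_g^\circ$ is the smooth family of curves $\cX_g^\circ\times_{\cT_g}\cY_g$. The projection $q:\Gamma_g\to\cX_{g+1}$ is given there by applying $\nu$ to the marking. Since $C_{F_P}$ has only one singular point, $F_P$ determines $(F,P)$. So over $\cX_g^\circ$ the composite $\Lambda L$ comes from a cycle on $\widetilde{\cT}_g$, which is finite and \'etale over $\cX_g^\circ$. We may therefore compute it over a single point $\xi\in\cX_g^\circ$.

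Let $q_\xi:Y_F\to\cX_{g+1}$ be the restriction of $q$ to the fiber over $\xi$. The zero-cycle $\Lambda L(\xi)$ is the pushforward of the refined intersection class on
\[
Y_F\times_{\cX_{g+1}}\Gamma_g.
\]
A point of this scheme is a pair $(P,\xi')$, where $\xi'$ is a marking of $(F,x)$ which has the same image as $\xi$ in $C_{F_P}$. The pairs with $\xi'=\xi$ form a copy of $Y_F$. The other pairs are isolated points, one for each $i$ and each transposition $\tau$ of the fiber over $x_i$ such that $\tau\xi\neq\xi$. For such a point $\xi'=\tau\xi$, and $P$ is the point for which $\nu$ glues the two points exchanged by $\tau$.

\textbf{The isolated points have multiplicity one.} We work in formal neighborhoods. By Weierstrass preparation, near the node of $C_{F_P}$ the universal cover over $\cT_{g+1}$ has an equation
\[
y^2=(z-a)^2+\theta,
\]
where $z$ is a coordinate on $\PP^1$, and $a,\theta$ are functions on $\cT_{g+1}$. By Lemma~\ref{lem:elm}(1) we have $\cY_g=\{\theta=0\}$, and on this locus $a$ is the function $a(P)$. Deforming the marking amounts to choosing a point of this double cover over $x_i$. Hence $\cX_{g+1}$ is defined over $\cT_{g+1}\times\Conf$ by
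\[
(y_i-x_i+a)(y_i+x_i-a)=\theta.
\]
The zero scheme of each factor maps isomorphically to $\cY_g\times\Conf$. These two smooth divisors are the germs of $\Gamma_g$ at $(P,\xi)$ and at $(P,\tau\xi)$. The curve $Y_F$ maps into one of them, and the equation of the other restricts on $Y_F$ to $\pm2(x_i-a)$. This has a simple zero, because $a:Y_F\to\PP^1$ is unramified over $x_i$.

\textbf{The total degree is $\delta_g$.} By the projection formula, it is the degree of $q_\xi^*q_*[\Gamma_g]$. Near the image of $q_\xi$, the map $\cX_{g+1}\to\cT_{g+1}\times\Conf$ is finite and flat. The divisor $q_*[\Gamma_g]$ agrees there with the pullback of $\mathcal{D}$, except possibly where the curve is singular over some $x_i$. That locus has codimension two, so the two divisors are equal. Now Lemma~\ref{lem:degree} applies.

Thus $\Lambda L(\xi)$ has degree $\delta_g$, and it differs from $\sum_{i,\tau}\tau\xi$ by a multiple of $\xi$. Hence it equals $\delta_g\xi-\sum_{i,\tau}(\xi-\tau\xi)$.
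\end{proof}

\begin{theorem}\label{thm:commutator}
Let $g\geq1$. On $\sV_g$ we have $\Lambda L-L\Lambda=\delta_g-\Omega$.
\end{theorem}
\begin{proof}
Put $\cZ=\cY_{g-1}\times_{\cT_{g-1}}\cY_{g-1}$, so that $\dim\cZ=\dim\cT_g$. Both composites have dimension $\dim\cX_g$, and $L\Lambda$ is supported on the image of $\widetilde{\cZ}$.

A point in the support of $\Lambda L$ comes from a form $(E^+,F^+)\in\cT_{g+1}$ with two singular points $Q',Q''$. These define subsheaves $E',E''\subset E^+$ of colength one, on which the form is regular. If $Q'=Q''$, our point is in the image of $\widetilde{\cT}_g$. If $Q'\neq Q''$, we claim that the form is regular on $E=E'\cap E''$. This is clear when $Q'$ and $Q''$ lie in different fibers. If they lie over the same point $a$, then $d=3$ and $E=E^+(-a)$. The cubic $F^+(a)$ has two distinct double roots, so it is zero, and the claim follows. Hence for $Q'\neq Q''$ our point is in the image of $\widetilde{\cZ}$.

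By Lemma~\ref{lem:dimension}, the class $\Xi=\Lambda L-L\Lambda-\delta_g+\Omega$ is a well-defined cycle. Each of its non-negligible components is the image of a dominating component of $\widetilde{\cT}_g$ or of $\widetilde{\cZ}$. Components of the first kind meet $\cX_g^\circ\times\cX_g$. On this open substack $L\Lambda=0$, because a smooth curve has no singular point, and so $\Xi=0$ by Lemma~\ref{lem:generic}.

For the second kind, let $\Sigma(F)\subset\PP^1$ be the image of the singular locus of $C_F$. Let $U\subset\cX_g\times\cX_g$ be the open substack of points outside the image of $\widetilde{\cT}_g$ for which $\Sigma(F')$, $\Sigma(F'')$ and $\{x_1,\ldots,x_m\}$ are pairwise disjoint. Every component of the second kind meets $U$. Consider over $U$ the fiber products
\[
\Gamma_{g-1}\times_{\cX_{g-1}}\Gamma_{g-1}\qquad\text{and}\qquad\Gamma_g\times_{\cX_{g+1}}\Gamma_g,
\]
which compute $L\Lambda$ and $\Lambda L$. In the first, one modification takes place in $\Sigma(F')$ and the other in $\Sigma(F'')$. In the second we have $Q'\neq Q''$, so the same is true by the claim above. Thus the two modifications are away from each other and from the $x_i$.

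Modifications at disjoint points commute, also in families. So the rules $E^+=E'+E''$ and $E=E'\cap E''$ give inverse isomorphisms between the two fiber products over $U$. The form $F$ on $E$ defines a smooth curve, since a point of $\Sigma(F)$ would lie in both $\Sigma(F')$ and $\Sigma(F'')$. Hence the fiber products are open in $\cX_{g-1}^{\sm}\times_{\cT_{g-1}}\cZ$, and are smooth of the expected dimension. On $U$ both composites are then the pushforward of the same fundamental class, and $\Xi=0$ there.

We conclude that $\Xi$ is negligible.
\end{proof}

\section{Computation of generators for $\CH^*(\cH_{d,g,n})$}\label{sec:hurwitz}
From now on $g\geq2$.

\subsection{Descent from large genus}
Let $\rho$ be the restriction from $[\cX_g/\PGL_2]$ to $[\cX_g^{\sm}/\PGL_2]$. By excision, $\rho(\sV_g)$ is the space of all alternating classes on the latter.

\begin{proposition}\label{prop:descent}
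If $dN<\delta_g$, then $\rho(\sV_g)=\rho(\sR_g)$.
\end{proposition}
\begin{proof}
The image of $L$ is supported on singular curves, so $\rho L=0$. The correspondence $\Omega$ restricts to $\cX_g^{\sm}$, and $\rho\Omega=\Omega\rho$.

The central element $\sum_\tau(1-\tau)$ of $\mathbb{Q}[S_d]$ has eigenvalues $0$ and $d$ on the permutation representation. For $d=3$ it has eigenvalues $0$, $3$ and $6$ on the regular representation. Therefore
\begin{equation}\label{eq:eigen}
\prod_{l=0}^N(\Omega-dl)=0
\end{equation}
over $\cX_g^\circ$. Since $\cX_g^{\sm}$ is finite over $\cT_g^{\sm}\times\Conf$, this identity of cycles holds over all of $\cX_g^{\sm}$.

Put $\Theta_r=\sum_{j=0}^{r-1}(\delta_{g+j}-\Omega)$ for $r\geq1$. We have $\delta_{g+j}>dN$ for all $j\geq0$, so by~\eqref{eq:eigen} every $\Theta_r$ is invertible on $\rho(\sV_g)$. Theorem~\ref{thm:commutator} and Proposition~\ref{prop:omega} give
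\[
\Lambda L^r\alpha=L^{r-1}(L\Lambda\alpha+\Theta_r\alpha)\qquad\text{for }\alpha\in\sV_g.
\]
As $\rho L=0$, induction on $r$ yields
\[
\rho\Lambda^rL^r\alpha=\Theta_1\cdots\Theta_r\,\rho\alpha.
\]
Hence $\rho(\sV_g)=\rho\Lambda^r(\sV_{g+r})$ for all $r$. For $r$ large we have $\sV_{g+r}=\sR_{g+r}$ by Lemma~\ref{lem:large}, and $\Lambda^r(\sR_{g+r})\subset\sR_g$ by Proposition~\ref{prop:lowering}.
\end{proof}

\subsection{Generators}
We use the following fact about a Brauer--Severi curve over a stack. If $\eta$ is the first Chern class of its dualizing sheaf, then the diagonal of its fiber square has class $-(\eta_1+\eta_2)/2$. In particular, $\eta$ generates its Chow ring over that of the base.

On $[\cX_g^{\sm}/\PGL_2]$, let $\psi_{ij}$ and $\eta_i$ be the cotangent classes at $p_{ij}\in C_F$ and at $x_i$.

\begin{lemma}\label{lem:generators}
If $dN<\delta_g$, then the $\psi_{ij}$ and the $\eta_i$ generate $\CH^*([\cX_g^{\sm}/\PGL_2])$ as an algebra over $\CH^*(\cH_{d,g})$.
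\end{lemma}
\begin{proof}
Let $S$ be the subalgebra that they generate. It contains $c_1(E_{x_i})$, by the fact above. If $d=3$, adjunction identifies $\cO(1)|_{C_F}$ with $\omega_{C_F/\PP^1}$. So $S$ also contains $\zeta_{ij}=c_1(\cO(1)_{p_{ij}})=\psi_{ij}-\eta_i$.

The stack $[\cB_g/\PGL_2]$ is open in a tower of Brauer--Severi curves over the stack of bundles $E$. Its Chow ring is generated by the $\eta_i$, the $\zeta_{ij}$ if $d=3$, and classes from the stack of bundles. The last ones pull back through $\cH_{d,g}$. So $\rho(\sR_g)\subset S$, and by Proposition~\ref{prop:descent} every alternating class is in $S$.

We now use induction on the number of indices with $\epsilon_i=2$. Every class is the sum of an alternating class and of classes fixed by some $\sigma_i$. Replacing $p_{i1},p_{i2}$ by the third root $p_{i3}$ of $F(x_i)$ makes $\cX_g^{\sm}$ a flat double cover of the analogous stack with $\epsilon_i=1$. Its involution is $\sigma_i$, so a class fixed by $\sigma_i$ is a pullback. By induction, it is enough to show that $\zeta_{i3}\in S$. The factorization of the non-zero cubic $F(x_i)$ gives an isomorphism
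\[
\bigotimes_{j=1}^3\ker\bigl(E_{x_i}\to\cO(1)_{p_{ij}}\bigr)\simeq\det E_{x_i}.
\]
Thus $\zeta_{i1}+\zeta_{i2}+\zeta_{i3}=2c_1(E_{x_i})$, and $\zeta_{i3}\in S$.
\end{proof}

\begin{proposition}\label{prop:hurwitz}
If $dn<\delta_g$, then the $\psi_i$ and the $\eta_i$ generate $\CH^*(\cH_{d,g,n})$ as an algebra over $\CH^*(\cH_{d,g})$.
\end{proposition}
\begin{proof}
Stratify $\cH_{d,g,n}$ by the partition of $\{1,\ldots,n\}$ which records the equalities among the $f(p_i)$. Consider a stratum whose partition has blocks of sizes $n_1,\ldots,n_m\leq d$. In a block of size $d$ the last point is determined by the others. So the stratum is open in $[\cX_g^{\sm}/\PGL_2]$, for $\epsilon_i=\min(n_i,d-1)$. Since $N\leq n$, Lemma~\ref{lem:generators} shows that its Chow ring is generated by restrictions of the classes in the statement.

The stratum is closed in the open substack where there are at least $m$ distinct images. There it is the preimage of a polydiagonal under the flat map given by $(f(p_1),\ldots,f(p_n))$. As the stratum is irreducible, its class is a polynomial in the $\eta_i$. We conclude by excision and the projection formula, with descending induction on $m$.
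\end{proof}

The next lemma is a standard argument; compare~\cite{Tot16}.

\begin{lemma}\label{lem:ckgp}
Let $X$ be a quotient stack of finite type over $k$. Suppose that $\CH_*(X)\to\CH_*(X_K)$ is surjective for every algebraically closed field $K\supset k$. Then $X$ has the CKgP.
\end{lemma}
\begin{proof}
Extension to the algebraic closure is injective on rational Chow groups, so the hypothesis holds for every field $K\supset k$. Let $T$ be an integral algebraic space of finite type. Taking $K=k(T)$, we see that every class on $X\times T$ is a pullback from $X$, up to a class supported over a proper closed subset of $T$. Noetherian induction gives the statement for algebraic spaces. It follows for quotient stacks by approximation, and in general by excision.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trigonal}]
For $d=3$ the inequality $dn<\delta_g$ reads $n\leq2g+7$. The ring $\CH^*(\cH_{3,g})$ is generated by $\kappa_1$, by~\cite[Theorem 1.1]{CL22}. So Proposition~\ref{prop:hurwitz} gives the generators. They are the same over every algebraically closed field of characteristic zero, and Lemma~\ref{lem:ckgp} gives the CKgP.
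\end{proof}

\section{The rings $\CH^*(\cM_{3,n})$ and $\CH^*(\cM_{4,n})$}\label{sec:final}
Let $g\in\{3,4\}$. The ranges of Theorem~\ref{thm:main} are both given by $n\leq g+11$.

\subsection{The case $n\leq g+11$}
\begin{proposition}\label{prop:positive}
If $n\leq g+11$, then $\CH^*(\cM_{g,n})$ is tautological, and $\cM_{g,n}$ has the CKgP.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:ckgp} it is enough to prove the first statement. We use that it is known for $n\leq2$, see~\cite{Fab90,CLa}, and we assume $n\geq3$.

\textbf{The hyperelliptic locus.} This is $\cH_{2,g,n}$, and $2n<8g+12$, so Proposition~\ref{prop:hurwitz} applies. The coarse space of $\cH_{2,g}$ is a finite quotient of $\cM_{0,2g+2}$, so $\CH^*(\cH_{2,g})=\mathbb{Q}$. It follows that $c_1(E)=-\frac{g+1}{2}\eta$, and the Hurwitz formula gives $\psi_i=\frac{1-g}{2}\eta_i$. Thus $\CH^*(\cH_{2,g,n})$ is generated by the $\psi_i$. The class of the hyperelliptic locus is pulled back from $\cM_g$, so it is tautological. By the projection formula, so is every class supported on this locus. It remains to treat the complement $\cM_{g,n}^{\mathrm{nh}}$.

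\textbf{Genus three.} A hyperelliptic curve of genus at least three has no map of degree $3$ to the line. On a plane quartic $C$, the pencils of degree $3$ are the $|\omega_C(-p)|$, for a unique $p\in C$. Hence $\cM_{3,1}^{\mathrm{nh}}\simeq\cH_{3,3}$, and $\cM_{3,n}^{\mathrm{nh}}$ is open in $\cH_{3,3,n-1}$. Since $n-1\leq13$, Theorem~\ref{thm:trigonal} applies. Each generator is pulled back from $\cM_{3,2}^{\mathrm{nh}}$ by a forgetful map, so it is tautological.

\textbf{Genus four.} The pencils of degree $3$ on a non-hyperelliptic curve have no base points, and are cut by the rulings of the quadric containing the canonical model. So $\cH_{3,4,n}\to\cM_{4,n}^{\mathrm{nh}}$ is finite of degree $2$, and it is flat since both stacks are smooth. Therefore $\CH^*(\cM_{4,n}^{\mathrm{nh}})$ is the ring of invariants of the covering involution.

Since $n\leq15$, Theorem~\ref{thm:trigonal} applies. The classes $\kappa_1$ and $\psi_i$ are invariant. Write $\eta_i=\eta_i^++\eta_i^-$, with $\eta_i^+$ invariant and $\eta_i^-$ anti-invariant. The ring of invariants is generated by
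\[
\kappa_1,\qquad\psi_i,\qquad\eta_i^+,\qquad\eta_i^-\eta_j^-.
\]
Each of these is pulled back from $\cM_{4,2}^{\mathrm{nh}}$ by a forgetful map, so it is tautological.
\end{proof}

\subsection{The case $n\geq g+12$}
Here $k=\mathbb{C}$. As recalled in the introduction, these cases were essentially known. We give a uniform proof on the open moduli stacks. In genus three the form below is the one given by the Teichm\"uller modular form of weight $9$, see~\cite{CFG20}.

\begin{proposition}\label{prop:negative}
If $n\geq g+12$, then $\CH^*(\cM_{g,n})$ has infinite dimension.
\end{proposition}
\begin{proof}
Let $\EE$ be the Hodge bundle on $\Mbar_g$, let $\lambda$ be its determinant, and let $\partial$ be the boundary divisor. The bundle $\EE_2$ with fibers $\mathrm{H}^0(\omega_C^{\otimes2})$ has determinant $13\lambda-\partial$, and the canonical bundle $\omega$ of the stack $\Mbar_g$ is $13\lambda-2\partial$; see~\cite[Section 2]{HM82}. The multiplication map $\Sym^2\EE\to\EE_2$ is generically surjective.

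For $g=3$, its determinant is a non-zero section of $9\lambda-\partial$, whose square is a section of $\omega(5\lambda)$. For $g=4$, its ninth exterior power is a non-zero section of $\Sym^2\EE\otimes\cO(8\lambda-\partial)$, whose tensor square is a section of $\EE^{\otimes4}\otimes\omega(3\lambda)$. Since $\det\EE\subset\EE^{\otimes g}$, in both cases we get a non-zero section of $\omega\otimes\EE^{\otimes n}$ for $n=g+12$.

The pushforward of the relative dualizing sheaf of $\Mbar_{g,j+1}\to\Mbar_{g,j}$ is the pullback of $\EE$. So $\omega\otimes\EE^{\otimes n}$ is the pushforward of the canonical bundle of $\Mbar_{g,n}$, and we have a non-zero holomorphic form of top degree on $\Mbar_{g,g+12}$. Quotient singularities are rational, so it gives such a form on a resolution $M$ of the coarse space. If $\CH_0(\cM_{g,g+12})$ had finite dimension, then $\CH_0(M)$ would be supported on a proper closed subset. By the decomposition of the diagonal~\cite{BS83}, $M$ would have no holomorphic form of top degree. This proves the case $n=g+12$.

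Finally, the pullback $\CH^*(\cM_{g,n})\to\CH^*(\cM_{g,n+1})$ is injective. Indeed, let $\pi$ be the universal curve over $\cM_{g,n}$, and suppose that $\pi^*\alpha$ is supported on the $n$ sections. The bundle $\omega_\pi(p_1+\cdots+p_n)$ is trivial along them. Multiplying by its first Chern class and pushing forward gives $(2g-2+n)\alpha=0$.
\end{proof}

The tautological ring has finite dimension, so Propositions~\ref{prop:positive} and~\ref{prop:negative} prove Theorem~\ref{thm:main}.

\begin{remark}\label{rmk:optimal}
For $g=3,4$, the conclusion of Theorem~\ref{thm:trigonal} fails for $n=2g+8$. Otherwise the proof of Proposition~\ref{prop:positive} would apply to $\cM_{g,g+12}$, contradicting Proposition~\ref{prop:negative}.
\end{remark}

\subsection{Cohomology}
\begin{proof}[Proof of Corollary~\ref{cor:cohomology}]
If an open substack of a smooth proper Deligne--Mumford stack has the CKgP, then its Chow ring surjects onto its pure cohomology, by~\cite[Lemma 4.3]{CLP24}. This gives the first statement.

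Let $n\leq14$, and stratify $\Mbar_{3,n}$ by dual graphs. By purity, each constituent of its cohomology is a Tate twist of a constituent of the pure cohomology of a product $\prod_v\cM_{g_v,n_v}$. This product has dimension at most $20$, and $2g_v+n_v\leq20$ for all $v$. The factors of genus $0$ contribute only Tate twists of $\mathbb{Q}_\ell$. So do those of genus $3$, by the first statement.

For the other factors we use the Leray spectral sequence. In genus one we need the cohomology of the local systems $\mathbb{V}_a$ on $\cM_{1,1}$, with $a\leq n_v-1\leq17$. Apart from Tate classes this is $S[a+2]$, see~\cite{Del71}. It is non-zero only for $a=10,14,16$.

In genus two we need the local systems $\mathbb{V}_{a,b}$ on $\cM_2=\mathcal{A}_2\setminus\Sym^2\mathcal{A}_1$, with $a+b\leq n_v\leq16$ even. By~\cite[Theorem 2.1]{Pet15}, their cohomology on $\mathcal{A}_2$ is made of Tate twists of $\mathbb{Q}_\ell$, $S[a-b+2]$, $S[a+3]$, $S[b+2]$, and of the representations attached to Siegel cusp forms of weight $(a-b,b+3)$. In our range the last ones contribute, apart from Tate classes, only $S[18]$ for $(a,b)=(7,7)$ and $S[6,8]$ for $(a,b)=(11,5)$; see~\cite[Section 4]{BF23}. On $\mathcal{A}_1\times\mathcal{A}_1$, the local system is a sum of twists of systems $\mathbb{V}_i\boxtimes\mathbb{V}_j$ with $i+j\leq a+b$, and at most one of $i,j$ reaches $10$.

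Thus each factor contributes only twists of the representations in the statement. Moreover, a factor with a non-Tate contribution has dimension at least $11$. There is at most one such factor, and the corollary follows.
\end{proof}

\end{document}
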